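\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\fA{\mathfrak A}
\newcommand\eps{\varepsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}
\renewcommand\phi{\varphi}

\begin{document}

\title[Representations of amenable Banach algebras]{Cotype and Hilbert space representations of amenable Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which amenable Banach algebras are isomorphic to closed algebras of Hilbert space operators. The answer depends only on the underlying Banach space: this happens if and only if the algebra has the approximation property and its dual has cotype $2$. In that case the bidual is isomorphic to an injective von Neumann algebra. The main step is a representation theorem which requires neither amenability nor an involution. If there is a constant $K$ such that for each element $a$ of a Banach algebra some $b$ satisfies $\|b\|,\|ba\|,\|a-aba\|\le K$, then the algebra is isomorphic to an operator algebra. We also characterize injective von Neumann algebras, up to isomorphism, among all dual Banach algebras.
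\end{abstract}

\maketitle

\section{Introduction}

Let $B(\cH)$ be the algebra of bounded operators on a complex Hilbert space $\cH$. An \emph{operator algebra} is a norm-closed subalgebra of some $B(\cH)$, and a \emph{representation} of a Banach algebra is a bounded homomorphism into some $B(\cH)$. Isomorphisms are bounded but need not be isometric.

For $C^*$-algebras, amenability is the same as nuclearity \cite{Con78,Haa83}. It was long expected that amenability would force an operator algebra to be isomorphic to a $C^*$-algebra. This is true for uniform algebras \cite{She77}, for algebras of compact operators \cite{Gif97} and for all commutative operator algebras \cite{MP16}, but Choi, Farah and Ozawa \cite{CFO14} showed that it fails in general. Clou\^atre and Marcoux \cite{CM} proved it for weak-$*$ closed subalgebras of products of matrix algebras, under Gifford's weaker hypothesis of total reduction. Their motivation was a non-selfadjoint form of Kadison's similarity problem: is every representation of such an algebra completely bounded? (A solution of Kadison's original problem has since been announced \cite{OAI}. We do not use it.)

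In all of this work the algebra is given on a Hilbert space. Most amenable Banach algebras, starting with $\ell^1(\mathbb Z)$, cannot be put on one. To know when amenability produces $C^*$-structure, one must therefore also answer the following.

\bigskip
\noindent\textbf{Question.} Which amenable Banach algebras are isomorphic to operator algebras?
\bigskip

The known general criteria involve the multiplication at all orders. That of Varopoulos \cite{Var75} asks for factorizations of all the multilinear forms $\omega(x_1\cdots x_n)$, $\omega\in\cA^*$. That of Blecher, Ruan and Sinclair \cite{BRS90} asks for norms on matrices of all sizes. In an operator algebra the bilinear forms $\omega(xy)$ factor through a Hilbert space, but Carne \cite{Car79} proved that this is not sufficient. In the positive direction, a Banach algebra that is linearly isomorphic to a space $C(\Omega)$ is isomorphic to an operator algebra \cite{Var75}. Tonge \cite{Ton76} extended this to algebras in which the forms $\omega(xy)$ are $2$-summing, a condition which already excludes the compact operators on $\ell^2$.

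Our main result answers the question, and shows that the answer does not depend on the multiplication at all.

\begin{thm}\label{T:main}
Let $\cA$ be an amenable Banach algebra. The following statements are equivalent.
\begin{enumerate}
\item[\rm(i)] $\cA$ is isomorphic to an operator algebra.
\item[\rm(ii)] The Banach space $\cA$ has the approximation property and $\cA^*$ has cotype $2$.
\item[\rm(iii)] Every bounded linear map $\cA\to\cA^*$ factors through a Hilbert space.
\item[\rm(iv)] For every $\omega\in\cA^*$, the form $(x,y)\mapsto\omega(xy)$ factors through a Hilbert space.
\item[\rm(v)] The closed left submodules of $\cA\oplus\cA$ are uniformly weakly complemented as Banach subspaces.
\item[\rm(vi)] There is a weak-$*$ homeomorphic algebra isomorphism of $\cA^{**}$ onto an injective von Neumann algebra.
\end{enumerate}
\end{thm}

For instance, any amenable multiplication on the Banach space of a $C^*$-algebra can be realized by Hilbert space operators. By \cite{CFO14}, one cannot add to the list that $\cA$ itself is isomorphic to a $C^*$-algebra.

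The paper is organized as follows. Section~\ref{S:pre} collects background material. The proof of Theorem~\ref{T:main} passes through a condition on single elements. We say that a Banach algebra $\cA$ has the \emph{regularization property} with constant $K\ge1$ if for every $a\in\cA$ there is $b\in\cA$ such that
\begin{equation}\label{E:reg}
\|b\|\le K,\qquad \|ba\|\le K,\qquad \|a-aba\|\le K.
\end{equation}
The point is that $K$ does not depend on $\|a\|$. In a $C^*$-algebra, the Tikhonov regularization $b=(1+a^*a)^{-1}a^*$ gives $K=1$. In Section~\ref{S:red} we show that an amenable algebra satisfying (iv) or (v) has this property. Section~\ref{S:rep} is the core of the paper. There we construct Hilbert spaces out of \eqref{E:reg} alone, without amenability.

\begin{thm}\label{T:rep}
Let $\cA$ be a Banach algebra with the regularization property with constant $K$. Then there is a representation $\theta$ of $\cA$ such that
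\[
\Delta^{-1}\|a\|\le\|\theta(a)\|\le\Delta\|a\|,\quad a\in\cA,
\]
where $\Delta$ depends only on $K$.
\end{thm}

This is a theorem of Gelfand--Naimark type with no involution, no order and no isometric hypothesis. The role of the pure states is played by normal vectors to the set of non-invertible elements, which we find by a smooth variational principle. The inner product comes from the Lindenstrauss--Tzafriri theorem. In Section~\ref{S:am} we complete the proof of Theorem~\ref{T:main} and obtain its weak-$*$ counterpart.

\begin{thm}\label{T:dual}
A dual Banach algebra is weak-$*$ homeomorphically isomorphic to an injective von Neumann algebra if and only if it is Connes-amenable and has the regularization property.
\end{thm}

\section{Preliminaries and background material}\label{S:pre}

\subsection{Amenability}
We refer to \cite{Run02} for amenability and to \cite{BLM04} for operator algebras. Biduals carry the first Arens product. By Johnson's theorem, $\cA$ is amenable if and only if it has an \emph{approximate diagonal} with some bound $C\ge1$. This is a net of finite sums
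\[
d_\alpha=\sum_i x_{\alpha,i}\otimes y_{\alpha,i},\qquad \sum_i\|x_{\alpha,i}\|\,\|y_{\alpha,i}\|\le C,
\]
such that $a\cdot d_\alpha-d_\alpha\cdot a\to0$ in the projective norm for all $a\in\cA$, and such that $e_\alpha=\sum_i x_{\alpha,i}y_{\alpha,i}$ is an approximate identity.

A \emph{dual Banach algebra} is a Banach algebra with a fixed predual for which multiplication is separately weak-$*$ continuous. It is \emph{Connes-amenable} if its weak-$*$ continuous derivations into normal dual bimodules are inner. Such an algebra is unital, and injective von Neumann algebras are Connes-amenable \cite{Run02}.

Let $\cM\subset B(\cH)$ be a weak-$*$ closed algebra containing $I$. An \emph{averaging net} for $\cM$ with bound $C\ge 1$ is a net of finite families $x_{\alpha,i},y_{\alpha,i}\in\cM$ with $\sum_i\|x_{\alpha,i}\|\,\|y_{\alpha,i}\|\le C$ such that
\[
E(T)=\text{weak-$*$}\lim_\alpha\sum_i x_{\alpha,i}Ty_{\alpha,i}
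\]
exists and belongs to $\cM'$ for every $T\in B(\cH)$, and $E(I)=I$.

\begin{lem}\label{L:avg}
The algebra $\cM$ has an averaging net if it is Connes-amenable, or if it is the weak-$*$ closure of the range of a non-degenerate representation of an amenable Banach algebra.
\end{lem}
\begin{proof}
In the second case, take a subnet of the image of an approximate diagonal.

In the first case, let $W$ be the space of those $\phi\in(\cM\widehat\otimes\cM)^*$ for which $a\mapsto a\cdot\phi$ and $a\mapsto\phi\cdot a$ are weak-$*$ to weak continuous. By \cite[Theorem 4.8]{Run04}, there is $D\in W^*$ with $a\cdot D=D\cdot a$ for all $a\in\cM$, whose image under the multiplication map is $I$. The space $W$ contains the functionals $x\otimes y\mapsto\psi(xTy)$ for $T\in B(\cH)$ and $\psi\in B(\cH)_*$. Extend $D$ to $(\cM\widehat\otimes\cM)^*$ and approximate it weak-$*$ by a bounded net of finite tensors.
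\end{proof}

\subsection{Geometry of Banach spaces}
A closed subspace $N$ of a Banach space $X$ is \emph{weakly $\lambda$-complemented} if $N^\perp$ is the range of a projection on $X^*$ of norm at most $\lambda$. Statement (v) of Theorem~\ref{T:main} means that one $\lambda$ works for all closed left submodules of $\cA\oplus\cA$, which we equip with the maximum norm.

We need three classical results. The first is the complemented subspaces theorem, which is valid over either scalar field. It is due to Lindenstrauss and Tzafriri \cite{LT71}, and in finite dimensions to Figiel, Lindenstrauss and Milman \cite[Section 6]{FLM77}; see also \cite{Kal08}.

\begin{thm}\label{T:LT}
For each $\lambda\ge1$ there is $D(\lambda)$ with the following property. If every finite-dimensional subspace of a Banach space $X$ is the range of a projection of norm at most $\lambda$, then there is an isomorphism $U$ of $X$ onto a Hilbert space with $\|U\|\,\|U^{-1}\|\le D(\lambda)$.
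\end{thm}

The second is the smooth variational principle of Deville, Godefroy and Zizler, together with the standard renorming that makes it applicable \cite[Theorems I.2.3 and II.2.6]{DGZ93}.

\begin{thm}\label{T:DGZ}
Let $X$ be a separable real Banach space.
\begin{enumerate}
\item[\rm(1)] There is a norm $|\cdot|$ on $X$, G\^ateaux differentiable away from $0$, with $\|x\|\le|x|\le2\|x\|$.
\item[\rm(2)] Let $\Sigma\subset X$ be closed and non-empty, let $f:\Sigma\to[0,\infty)$ be continuous and let $\eps>0$. There is a G\^ateaux differentiable, $\eps$-Lipschitz function $g:X\to[-\eps,\eps]$ such that $f+g$ attains its minimum on $\Sigma$.
\end{enumerate}
\end{thm}

The third is Pisier's factorization theorem \cite[Theorem 4.1]{Pis86}.

\begin{thm}\label{T:Pis}
If $X$ has the approximation property and both $X^*$ and $Y$ have cotype $2$, then every bounded linear map $X\to Y$ factors through a Hilbert space.
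\end{thm}

\section{A reduction to the regularization property}\label{S:red}

The conditions in \eqref{E:reg} are affine in $b$, so they can be checked by duality. Let us say that $(\omega_1,\omega_2,\omega_3)\in(\cA^*)^3$ is a \emph{test triple} for $a\in\cA$ if $\sum_j\|\omega_j\|\le1$ and
\begin{equation}\label{E:test}
\omega_1(b)+\omega_2(ba)=\omega_3(aba),\quad b\in\cA.
\end{equation}
By the Hahn--Banach theorem, the distance in the maximum norm from $(0,0,a)$ to the subspace $\{(b,ba,-aba):b\in\cA\}$ is the supremum of $|\omega_3(a)|$ over all test triples for $a$. Thus $\cA$ has the regularization property as soon as these numbers are bounded independently of $a$.

Both results of this section rest on averaging a projection onto a graph. Graph subspaces are used in a similar way for operator algebras in \cite{Gif97,MP16}. In the first result, however, the algebra does not act on the Hilbert space that appears.

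\begin{prop}\label{P:forms}
Let $\cA$ be amenable, and suppose that $(x,y)\mapsto\omega(xy)$ factors through a Hilbert space for every $\omega\in\cA^*$. Then $\cA$ has the regularization property.
\end{prop}
\begin{proof}
By the closed graph theorem, there is $\gamma$ such that the form associated with $\omega$ has a factorization of norm at most $\gamma\|\omega\|$. Let $(\omega_1,\omega_2,\omega_3)$ be a test triple for $a$. Write
\[
\omega_j(xy)=\ip{v_j(y)}{w_j(x)},
\]
where $v_j:\cA\to\cH_j$ is linear, $w_j:\cA\to\cH_j$ is conjugate linear, and both have norm at most $(\gamma\|\omega_j\|)^{1/2}$. View all these maps as taking values in $\cH_1\oplus\cH_2\oplus\cH_3$, and put $v=v_2+v_3$ and $w=w_1+w_2$. Each of $v_1,v,w_3,w$ has norm at most $\gamma^{1/2}$.

Let $P$ be the orthogonal projection onto the closure of $\{v_1(y)+v(ya):y\in\cA\}$. Taking $b=xy$ in \eqref{E:test} gives
\[
\ip{v_1(y)+v(ya)}{w(x)-w_3(ax)}=0,
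\]
so that $Pw_3(ax)=Pw(x)$ for all $x$. Consider the bounded bilinear form $\beta(x,y)=\ip{Pv(y)}{w_3(x)}$. We have $\beta(ax,y)=\ip{Pv(y)}{w(x)}$, and hence
\begin{align*}
\omega_3(xya)&=\ip{P(v_1(y)+v(ya))}{w_3(x)}\\
&=\ip{Pv_1(y)}{w_3(x)}+\ip{Pv(y)}{w(x)}+\big(\beta(x,ya)-\beta(ax,y)\big).
\end{align*}
Sum this identity over the terms of an approximate diagonal with bound $C$. The left side tends to $\omega_3(a)$ and the last bracket tends to $0$. Therefore $|\omega_3(a)|\le2C\gamma$.
\end{proof}

The averaging in the next proof is the usual one for weakly complemented submodules; see \cite{CL89}.

\begin{prop}\label{P:compl}
Let $\cA$ be amenable, and suppose that every closed left submodule of $\cA\oplus\cA$ is weakly $\lambda$-complemented. Then $\cA$ has the regularization property.
\end{prop}
\begin{proof}
Fix $a\in\cA$ and let $N=\{(x,xa):x\in\cA\}$, so that $N^{\perp\perp}=\{(m,ma):m\in\cA^{**}\}$. If $R$ is a projection onto $N^\perp$ of norm at most $\lambda$, then $(I-R)^*$ restricts to a map $Q:\cA\oplus\cA\to N^{\perp\perp}$ which is the identity on $N$. Take an approximate diagonal with bound $C$. With all limits taken weak-$*$ along a cofinal ultrafilter, put
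\[
S(z)=\lim_\alpha\sum_i x_{\alpha,i}Q(y_{\alpha,i}z).
\]
Then $S:\cA\oplus\cA\to N^{\perp\perp}$ is a left module map, it is the identity on $N$, and $\|S\|\le C(1+\lambda)$. Write
\[
(m_1,m_1a)=\lim_\alpha S(e_\alpha,0),\qquad (m_2,m_2a)=\lim_\alpha S(0,e_\alpha).
\]
Both have norm at most $C^2(1+\lambda)$. The first coordinate of $S(x,x')$ is $xm_1+x'm_2$, so $x=xm_1+xam_2$ for all $x\in\cA$. Taking $x=e_\alpha$ and multiplying by $a$ on the right, we find in the limit that $\|a-am_2a\|\le C^3(1+\lambda)$.

For a test triple, \eqref{E:test} extends to $b=m_2$ by weak-$*$ continuity. Thus
\[
|\omega_3(a)|=|\omega_1(m_2)+\omega_2(m_2a)+\omega_3(a-am_2a)|\le C^3(1+\lambda).\qedhere
\]
\end{proof}

\section{Representations of algebras with the regularization property}\label{S:rep}

Throughout this section, $\cA$ is a Banach algebra with the regularization property with constant $K$. Applying \eqref{E:reg} to $ta$, we see that for every $a\in\cA$ and $t>0$ there is $b\in\cA$ with
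\begin{equation}\label{E:regt}
\|b\|\le Kt,\qquad\|ba\|\le K,\qquad\|a-aba\|\le K/t.
\end{equation}
Let $\cB=\mathbb C1\oplus\cA$ be the algebra obtained by adjoining a new unit, with the $\ell^1$ norm. Let $\Sigma\subset\cB$ be the closed set of non-invertible elements, and put
\[
\rho(x)=\operatorname{dist}(x,\Sigma),\quad x\in\cB.
\]

The regularization property enters only through the next two lemmas. The first is the classical passage from approximate units to approximate identities \cite{DW79}.

\begin{lem}\label{L:units}
Let $\cI\subset\cA$ be a left ideal, let $x_1,\dots,x_m\in\cI$ and let $\eps>0$. There is $u\in\cI$ with $\|u\|\le K$ and $\|x_j(1-u)\|<\eps$ for all $j$.
\end{lem}
\begin{proof}
For $m=1$, take $u=bx_1$ with $b$ as in \eqref{E:regt} and $t$ large.

Next, we claim that for each $\delta>0$ there is $w\in\cI$, with no control on its norm, such that $\|x_j(1-w)\|<\delta$ for all $j$. By induction, choose $w'\in\cI$ with $\|x_j(1-w')\|<\delta/(1+K)$ for $j<m$. Choose $u'\in\cI$ with $\|u'\|\le K$ and $\|x_m(1-w')(1-u')\|<\delta$. Then $w=w'+u'-w'u'$ works.

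Finally, choose $u\in\cI$ with $\|u\|\le K$ and $\|w(1-u)\|<\delta$. Since
\[
x_j(1-u)=x_j(1-w)(1-u)+x_jw(1-u),
\]
we have $\|x_j(1-u)\|\le(1+K+\|x_j\|)\delta$.
\end{proof}

The second lemma says that an element with a large inverse is close to $\Sigma$. The inequality \eqref{E:ultra} used in its proof is the semiprime version of Mathieu's ultraprimeness \cite{Mat89}.

\begin{lem}\label{L:dist}
There is $L$, depending only on $K$, such that $\|x^{-1}\|\le L/\rho(x)$ for every invertible $x\in\cB$.
\end{lem}
\begin{proof}
We first find $c>0$, depending only on $K$, such that for each $g\in\cB$ there is $w\in\cB$ with
\begin{equation}\label{E:ultra}
\|w\|\le1,\qquad\|gwg\|\ge c\|g\|^2.
\end{equation}
For $g\in\cA$ this holds with $c_0=1/(4K^2)$: normalize $g$ and use \eqref{E:regt} with $t=2K$. Now let $g=\mu1+r$ with $r\in\cA$ and $|\mu|+\|r\|=1$. If $|\mu|\ge c_0/16$, then $\|g^2\|\ge c_0^2/256$. Otherwise $\|r\|\ge1/2$, and the element $w$ chosen for $r$ satisfies $\|gwg\|\ge c_0/4-2|\mu|\ge c_0/8$. So $c=c_0^2/256$ works.

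Let $x$ be invertible and $m=\|x^{-1}\|$. Choose $w$ as in \eqref{E:ultra} for $g=x^{-1}$, and put $R=2/(cm)$. Suppose that $x+\mu w$ is invertible for all $|\mu|\le R$. The derivative of $\mu\mapsto(x+\mu w)^{-1}$ at $0$ is $-gwg$, so Cauchy's estimate gives
\[
\max_{|\mu|=R}\|(x+\mu w)^{-1}\|\ge Rcm^2=2m.
\]
Thus, within distance $2/(cm)$ of $x$, there is either a point of $\Sigma$ or an invertible element whose inverse has norm at least $2m$. In the second case we repeat the argument from the new point. The total distance travelled is at most $4/(cm)$. If the process never stops, then the points converge and their inverses are unbounded, so the limit lies in $\Sigma$. In all cases $\rho(x)\le4/(cm)$.
\end{proof}

We now construct substitutes for the irreducible representations of a $C^*$-algebra. We regard $\cB^*$ as a contractive left $\cB$-module via $(x\phi)(x')=\phi(x'x)$. The key formula \eqref{E:exc} below is modelled on the excision of pure states \cite{AAP86}.

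\begin{prop}\label{P:pure}
Assume that $\cA$ is separable, and let $a\in\cA$ have norm $1$. There are a closed submodule $X\subset\cB^*$ and a bounded sequence $(p_n)$ in $\cA$ with the following properties.
\begin{enumerate}
\item[\rm(1)] $\|a\omega\|\ge\|\omega\|/(24L)$ for some non-zero $\omega\in X$.
\item[\rm(2)] $\phi(p_nx)=\phi(x)$ for all $\phi\in X$, $x\in\cB$ and $n\ge1$.
\item[\rm(3)] $\|p_n\phi\|\to0$ for every $\phi\in X$ with $\phi(1)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: a normal vector to $\Sigma$.} If we had $\rho(1-\lambda a)>1/6$ for all $|\lambda|\le12L$, then $(1-\lambda a)^{-1}$ would be bounded by $6L$ on that disc by Lemma~\ref{L:dist}, and Cauchy's estimate would give $\|a\|\le1/2$. Since $\rho(1)=1$ and $\rho$ is continuous, there is therefore $\lambda$ with $|\lambda|\le12L$ such that $y_0=1-\lambda a$ satisfies $\rho(y_0)=1/6$.

Apply Theorem~\ref{T:DGZ} to the real Banach space underlying $\cB$, with $\eps=1/12$. We obtain $g$ such that
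\[
f(x)=|x-y_0|+g(x)
\]
attains its minimum over $\Sigma$ at a point $y\in\Sigma$. Then $y\ne y_0$ and
\begin{equation}\label{E:close}
\|y-y_0\|\le|y-y_0|\le2\rho(y_0)+2\eps=1/2.
\end{equation}
The function $f$ is $3$-Lipschitz on $\cB$ and G\^ateaux differentiable at $y$. Let $\omega\in\cB^*$ be the complex linear functional with $\operatorname{Re}\omega=-f'(y)$. The derivative of $f$ at $y$ in the direction $(y-y_0)/\|y-y_0\|$ is at least $1-\eps$. Hence there is $z_0\in\cB$ with $\omega(z_0)=1$ and $\|z_0\|\le2$.

For $x\in\cB$ and $x'\in\Sigma$ we have $f(y)\le f(x')\le f(x)+3\|x-x'\|$. So $3\rho(x)\ge f(y)-f(x)$, and consequently
\begin{equation}\label{E:normal}
3\rho(y+sz)\ge s\operatorname{Re}\omega(z)-o(s)\quad\text{as }s\downarrow0.
\end{equation}
Because $f$ is Lipschitz, this holds uniformly for $z$ in any compact set.

\emph{Step 2: excision.} Let $z\in\ker\omega$ and $R>0$. By \eqref{E:normal}, for all small $s>0$ we have $\rho(y+s(z_0+\mu z))\ge s/4$ whenever $|\mu|\le R$. By Lemma~\ref{L:dist}, the analytic function
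\[
\mu\mapsto s(y+sz_0+s\mu z)^{-1}
\]
is then bounded by $4L$ on the disc $|\mu|\le R$. Its value at $0$ is
\[
G_s=s(y+sz_0)^{-1},
\]
and its derivative at $0$ is $-G_szG_s$. Hence $\|G_s\|\le4L$ and $\|G_szG_s\|\le4L/R$ for all small $s$. Since $R$ is arbitrary, $G_szG_s\to0$. Taking $z=x-\omega(x)z_0$, we obtain
\begin{equation}\label{E:exc}
\lim_{s\downarrow0}\|G_sxG_s-\omega(x)G_sz_0G_s\|=0,\quad x\in\cB.
\end{equation}

Next, observe that
\begin{equation}\label{E:res}
1-G_sz_0=(y+sz_0)^{-1}y,\qquad1-z_0G_s=y(y+sz_0)^{-1}.
\end{equation}
As $y$ is not invertible, $1$ is in the spectrum of $G_sz_0$. Thus $\|(G_sz_0)^2\|\ge1$, and so $\|G_sz_0G_s\|\ge1/2$. Moreover, \eqref{E:res} shows that $G_sy=s(1-G_sz_0)$ and $yG_s=s(1-z_0G_s)$ tend to $0$. Applying \eqref{E:exc} to $xy$ and to $yx$ now gives
\begin{equation}\label{E:kill}
\omega(xy)=\omega(yx)=0,\quad x\in\cB.
\end{equation}

\emph{Step 3: the module.} Let $X$ be the norm closure of $\cB\omega$ in $\cB^*$. By \eqref{E:kill}, we have $y\omega=0$, and every $\phi\in X$ vanishes on $y\cB$. By \eqref{E:close},
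\[
\|\omega-\lambda a\omega\|=\|(y_0-y)\omega\|\le\|\omega\|/2,
\]
which gives (1).

By \eqref{E:close} again, the scalar part $\nu$ of $y$ is non-zero. Choose small numbers $s_n\downarrow0$ and put
\[
p_n=(1-\nu^{-1}y)z_0G_{s_n}.
\]
This is a bounded sequence in $\cA$. By \eqref{E:res} we have $1-p_n\in y\cB$, which gives (2).

Finally, $y\omega=0$ and \eqref{E:res} imply that $G_sz_0\omega=\omega$. So for $\phi=x\omega$, formula \eqref{E:exc} yields
\[
G_s\phi=G_sxG_sz_0\omega=\omega(x)G_sz_0G_sz_0\omega+o(1)=\phi(1)\omega+o(1).
\]
Since the $G_s$ are bounded, $G_s\phi\to\phi(1)\omega$ for every $\phi\in X$. This gives (3).
\end{proof}

\begin{prop}\label{P:hilb}
Let $X\subset\cB^*$ be as in Proposition~\ref{P:pure}. Every finite-dimensional subspace $F\subset X$ is the range of a projection on $X$ of norm at most $1+K$.
\end{prop}
\begin{proof}
The algebra $\ell^\infty(\cA)$ of bounded sequences has the regularization property with constant $K$, since \eqref{E:reg} can be solved in each coordinate. Consider its left ideal
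\[
\cI=\{(a_n)\in\ell^\infty(\cA):\|a_n\phi\|\to0\text{ for all }\phi\in F\}.
\]
Let $F_\perp=\{x\in\cB:\phi(x)=0\text{ for all }\phi\in F\}$. If $x\in F_\perp$ and $\phi\in F$, then $(x\phi)(1)=0$. Hence $(p_nx)_n\in\cI$ by property (3).

Let $\Lambda\subset F_\perp$ be finite and let $\eps>0$. Lemma~\ref{L:units}, applied in $\ell^\infty(\cA)$, gives $(u_n)\in\cI$ with $\|u_n\|\le K$ and $\|p_nx(1-u_n)\|<\eps$ for all $x\in\Lambda$ and all $n$. Put $q=1-u_n$, where $n$ is so large that $\|q\phi-\phi\|\le\eps\|\phi\|$ for all $\phi\in F$. By property (2), for $\phi\in X$ and $x\in\Lambda$ we have
\[
|(q\phi)(x)|=|\phi(xq)|=|\phi(p_nxq)|\le\eps\|\phi\|.
\]
Let $P:X\to\cB^*$ be a point weak-$*$ cluster point of the maps $\phi\mapsto q\phi$, as $\Lambda$ increases and $\eps\to0$. Then $\|P\|\le1+K$, and $P$ is the identity on $F$. Its range annihilates $F_\perp$. Since $F$ is weak-$*$ closed, that range is $F$.
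\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rep}]
Suppose first that $\cA$ is separable, and let $D=D(1+K)$ be as in Theorem~\ref{T:LT}. Given $a\in\cA$ of norm $1$, take $X$ from Proposition~\ref{P:pure}. By Proposition~\ref{P:hilb}, $X$ is $D$-isomorphic to a Hilbert space. Transporting the module action gives a representation $\theta_a$ with $\|\theta_a\|\le D$ and $\|\theta_a(a)\|\ge1/(24LD)$. The direct sum of the $\theta_a$ satisfies the theorem with $\Delta=24LD$.

In general, every countable subset of $\cA$ lies in a countable $\mathbb Q[i]$-subalgebra which contains a solution $b$ of \eqref{E:reg} for each of its elements $a$. By continuity, its closure has the regularization property with constant $K+1$. So $\cA$ is the directed union of separable closed subalgebras $\cA_j$ which admit representations $\theta_j$ as in the theorem, with a common $\Delta$. The ultraproduct of the $\theta_j$ along a cofinal ultrafilter is the required representation.
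\end{proof}

\section{Amenable algebras with a von Neumann bidual}\label{S:am}

It remains to pass from operator algebras to von Neumann algebras. In the next three statements, $\cM\subset B(\cH)$ is a weak-$*$ closed algebra containing $I$ which has an averaging net with bound $C$, and $E$ is the associated map. Part (1) of the first lemma is due to Gifford \cite{Gif97}. Part (2) is a version of Proposition~\ref{P:forms} for columns.

\begin{lem}\label{L:col}
Let $\cM$ act diagonally on $\cK=\cH^{(\infty)}$.
\begin{enumerate}
\item[\rm(1)] Every closed invariant subspace of $\cK$ is the range of an idempotent of norm at most $C$ commuting with $\cM$. Moreover, $\cM=\cM''$.
\item[\rm(2)] For every finite column $Z$ over $\cM$, there is a row $b$ over $\cM$ such that $b$, $bZ$ and $Z-ZbZ$ have norm at most $C$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $P$ is the orthogonal projection onto an invariant subspace, then the weak-$*$ limit of $\sum_i x_{\alpha,i}Py_{\alpha,i}$ is such an idempotent. Its matrix entries lie in $\cM'$. So every $T\in\cM''$ satisfies $T\xi\in\overline{\cM\xi}$ for all $\xi\in\cK$, whence $T\in\cM$.

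(2) Let $Z$ have entries $Z_1,\dots,Z_n$. The triples $(b,bZ,-ZbZ)$ form a weak-$*$ closed subspace, so the distance to it from $(0,0,Z)$ is attained and is computed by normal functionals. Thus, let $\xi_1,\eta_3\in\cK^n$ and $\xi_2,\xi_3,\eta_1,\eta_2\in\cK$ satisfy $\sum\|\xi_j\|^2\le1$, $\sum\|\eta_j\|^2\le1$ and
\[
\ip{b\xi_1}{\eta_1}+\ip{bZ\xi_2}{\eta_2}=\ip{bZ\xi_3}{Z^*\eta_3}
\]
for all rows $b$. We must show that $|\ip{Z\xi_3}{\eta_3}|\le C$.

Put $\zeta=(0,\xi_2,\xi_3)\in\cK^3$. The identity above says that $(\eta_1,\eta_2,-Z^*\eta_3)$ is orthogonal to the invariant subspace generated by the vectors $(\xi_{1,i},0,0)+Z_i\zeta$, $1\le i\le n$. Let $e=[e_{jk}]$ be an idempotent onto this subspace as in (1). Since $e$ fixes the generating vectors, we have $Z_i\xi_3=e_{31}\xi_{1,i}+Z_i(e\zeta)_3$. Pairing with $\eta_3$ and using that $e\zeta\perp(\eta_1,\eta_2,-Z^*\eta_3)$, we get
\[
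\ip{Z\xi_3}{\eta_3}=\sum_i\ip{e_{31}\xi_{1,i}}{\eta_{3,i}}+\ip{e\zeta}{(\eta_1,\eta_2,0)}.
\]
This has modulus at most $C(\|\xi_1\|\,\|\eta_3\|+\|\zeta\|\,\|(\eta_1,\eta_2)\|)\le C$.
\end{proof}

Let $\cS$ be the point weak-$*$ closure of the set of maps
\[
T\mapsto\sum_{i=1}^nz_i^*Tz_i,\quad z_1,\dots,z_n\in\cM,
\]
on $B(\cH)$. It is a convex cone of positive maps. Since the generating maps are normal, it is closed under composition. Each $\Phi\in\cS$ satisfies $\Phi(Tm)=\Phi(T)m$ for $m\in\cM'$, and the sets $\{\Phi\in\cS:\Phi(I)\le RI\}$ are compact. We write $\cS(h)=\{\Phi(h):\Phi\in\cS\}$. The next proof adapts the self-improving estimate of \cite{LT71}.

\begin{lem}\label{L:sqrt}
Let $R_0=2(1+C^2)^4$. For every invertible $h\in\cS(I)$ there is $h'\in\cS(h)$ with $I\le h'\le R_0I$.
\end{lem}
\begin{proof}
After rescaling, $I\le h\le RI$ for some $R$. Put $t=R^{-1/4}$. By convexity, $h$ is the strong limit of a net $Z_\beta^*Z_\beta$, where the $Z_\beta$ are finite columns over $\cM$. Apply Lemma~\ref{L:col} to $tZ_\beta$ to get $b_\beta$, and let $u_\beta=tb_\beta Z_\beta$. Then $\|u_\beta\|\le C$, and for $\xi,\eta\in\cH$,
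\[
\|u_\beta\xi\|\le Ct\|Z_\beta\xi\|,\qquad|\ip{(I-u_\beta)\xi}{Z_\beta^*Z_\beta\eta}|\le Ct^{-1}\|\xi\|\,\|Z_\beta\eta\|.
\]
Let $u\in\cM$ be a weak-$*$ cluster point of $(u_\beta)$. Passing to the limit, and then taking $\eta=(I-u)\xi$, gives
\[
\|u\xi\|\le Ct\|h^{1/2}\xi\|,\qquad\|h^{1/2}(I-u)\|\le Ct^{-1}.
\]
Let $k=(I-u)^*h(I-u)+t^2h\in\cS(h)$. Then $k\le(1+C^2)R^{1/2}I$, while
\[
\|\xi\|\le\|h^{1/2}(I-u)\xi\|+Ct\|h^{1/2}\xi\|\le(1+C^2)^{1/2}\ip{k\xi}{\xi}^{1/2}.
\]
Thus $I\le(1+C^2)k\le(1+C^2)^2R^{1/2}I$. The iterates of $R\mapsto(1+C^2)^2R^{1/2}$ converge to $R_0/2$, so finitely many repetitions finish the proof.
\end{proof}

We combine this with a minimality argument in the spirit of Hamana's construction of injective envelopes \cite{Ham79}.

\begin{prop}\label{P:vN}
The algebra $\cM$ is similar to an injective von Neumann algebra.
\end{prop}
\begin{proof}
Rescale the averaging net so that $\sum_ix_{\alpha,i}x_{\alpha,i}^*\le CI$ and $\sum_iy_{\alpha,i}^*y_{\alpha,i}\le CI$. Pass to a subnet along which $\sum_iy_{\alpha,i}^*Ty_{\alpha,i}$ converges weak-$*$ for all $T$, and call the limit $\Psi_0(T)$. For $T,z,S\in B(\cH)$ and $\xi\in\cH$, the vectors $\sum_ix_{\alpha,i}(Ty_{\alpha,i}z-y_{\alpha,i}zS)\xi$ converge weakly to $(E(T)z-zS)\xi$. Hence
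\begin{equation}\label{E:CS}
\|(E(T)z-zS)\xi\|^2\le C\lim_\alpha\sum_i\|(Ty_{\alpha,i}z-y_{\alpha,i}zS)\xi\|^2.
\end{equation}
Taking $T=0$ and $z=S=I$ shows that $\Psi_0(I)\ge C^{-1}I$.

For $h\in\cS(I)$ with $I\le h\le R_0I$, let $O(h)=\{k\in\cS(h):I\le k\le R_0I\}$. This set contains $h$, and it is weak-$*$ compact because $\Phi(h)\le R_0I$ implies $\Phi(I)\le R_0I$. Also, $O(k)\subset O(h)$ for $k\in O(h)$. By Zorn's lemma we can choose $h$ with $O(h)$ minimal, so that $h\in O(k)$ for every $k\in O(h)$. By Lemma~\ref{L:sqrt}, some map in $\cS$ sends $\Psi_0(h)$ into $O(h)$. Therefore there is $\Psi\in\cS$ with
\[
\Psi(\Psi_0(h))=h.
\]
Conjugate $\cM$ and its averaging net by $h^{1/2}$. This replaces each $\Phi\in\cS$ by $h^{-1/2}\Phi(h^{1/2}\cdot h^{1/2})h^{-1/2}$. After increasing $C$, we may thus assume that the positive map $\Theta=\Psi\circ\Psi_0$ is unital. Then $I=\Psi(\Psi_0(I))\le C\Psi(I)$.

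The fixed points of $\Theta$ form a self-adjoint space containing $\cM'$. We claim that this space equals $\cM'$. Since $E$ is a projection onto $\cM'$, it suffices to show that $T=0$ whenever $\Theta(T)=T$ and $E(T)=0$. For $z\in\cM$, inequality \eqref{E:CS} with $S=T$ reads
\[
C^{-1}T^*z^*zT\le z^*\Psi_0(T^*T)z-z^*\Psi_0(T^*)zT-T^*z^*\Psi_0(T)z+T^*z^*\Psi_0(I)zT.
\]
Sum over finite families of elements $z$ and pass to the limit defining $\Psi$. We obtain
\[
C^{-1}T^*\Psi(I)T\le\Theta(T^*T)-T^*T.
\]
Hence $(1+C^{-2})T^*T\le\Theta(T^*T)\le\|T\|^2I$, and so $T=0$.

It follows that $\cM'$ is a von Neumann algebra. It is the range of the bounded bimodule projection $E$, so it is injective by a theorem of Bunce and Paschke \cite{BP78}. Its commutant is then injective as well, and it equals $\cM$ by Lemma~\ref{L:col}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
(i)$\Rightarrow$(vi). We may assume that $\cA$ is a closed subalgebra of a $C^*$-algebra $\fA$. Then $\cA^{**}$ is the weak-$*$ closure of $\cA$ in $\fA^{**}\subset B(\cH)$. A weak-$*$ cluster point $e$ of a bounded approximate identity of $\cA$ is a unit for $\cA^{**}$. Restriction to $e\cH$ is a weak-$*$ homeomorphic isomorphism of $\cA^{**}$ onto a weak-$*$ closed algebra, and $\cA$ acts non-degenerately on $e\cH$. Apply Lemma~\ref{L:avg} and Proposition~\ref{P:vN}.

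(vi)$\Rightarrow$(ii). The space $\cA^*$ is isomorphic to the predual of an injective von Neumann algebra $\cN$. The predual of any von Neumann algebra has cotype $2$ \cite{TJ74}. Since $\cN$ is semidiscrete, $\cN_*$ has the approximation property; see \cite{EL77} and \cite[Theorem 9.3.4]{BO08}. The approximation property passes from $\cA^*$ to $\cA$.

(ii)$\Rightarrow$(iii) is Theorem~\ref{T:Pis}, and (iii)$\Rightarrow$(iv) is trivial.

(vi)$\Rightarrow$(v). Identify $\cA^{**}$ with $\cN$. If $N\subset\cA\oplus\cA$ is a closed left submodule, then $N^{\perp\perp}$ is a weak-$*$ closed left submodule of the space of rows $\cN\oplus\cN$. It therefore equals $(\cN\oplus\cN)p$ for a projection $p\in\mathbb M_2(\cN)$. Right multiplication by $1-p$ is weak-$*$ continuous. Its preadjoint is a projection onto $N^\perp$, whose norm is bounded independently of $N$.

Finally, each of (iv) and (v) implies the regularization property, by Propositions~\ref{P:forms} and~\ref{P:compl}. That property implies (i) by Theorem~\ref{T:rep}.
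\end{proof}

The proof shows that the regularization property can be added to the list of equivalent statements in Theorem~\ref{T:main}.

\begin{proof}[Proof of Theorem~\ref{T:dual}]
Both properties hold for injective von Neumann algebras and are invariant under weak-$*$ homeomorphic isomorphisms.

Conversely, let $\cM$ have both properties. By Theorem~\ref{T:rep}, $\cM$ is isomorphic to an operator algebra, so $\cM^{**}$ is weak-$*$ homeomorphically isomorphic to a weak-$*$ closed operator algebra. The adjoint of the inclusion $\cM_*\subset\cM^*$ is a weak-$*$ continuous homomorphism of $\cM^{**}$ onto $\cM$. The quotient of a dual operator algebra by a weak-$*$ closed ideal is a dual operator algebra \cite[Proposition 2.7.11]{BLM04}. So we may assume that $\cM$ is a weak-$*$ closed subalgebra of some $B(\cH)$. Restricting to the range of its unit, we may assume that $I\in\cM$. Apply Lemma~\ref{L:avg} and Proposition~\ref{P:vN}.
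\end{proof}

We record some consequences.

\begin{cor}
Let $\cA$ be an amenable Banach algebra.
\begin{enumerate}
\item[\rm(1)] If $\cA$ is linearly isomorphic to an amenable operator algebra, or to a Banach space quotient of a $C^*$-algebra, then $\cA$ is isomorphic to an operator algebra.
\item[\rm(2)] If $\cA$ is commutative, then it is isomorphic to some $C_0(\Omega)$ if and only if it has the approximation property and $\cA^*$ has cotype $2$.
\item[\rm(3)] $\cA$ is not linearly isomorphic to $B(\ell^2)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Statement (iii) of Theorem~\ref{T:main} depends only on the Banach space, which settles the first case. For the second, let $q:\fA\to\cA$ be a bounded linear surjection from a $C^*$-algebra, and let $T:\cA\to\cA^*$ be bounded. By the non-commutative Grothendieck theorem \cite{Haa85}, $q^*Tq$ factors through a Hilbert space. As $q^*$ is bounded below, $x\mapsto\|Tqx\|$ is dominated by a continuous Hilbertian seminorm on $\fA$. The quotient seminorm on $\cA$ is continuous and Hilbertian, and it dominates $T$. So (iii) holds.

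(2) Combine Theorem~\ref{T:main} with the main result of \cite{MP16}.

(3) Otherwise, (1) and Theorem~\ref{T:main} would give $B(\ell^2)$ the approximation property, contrary to \cite{Sza81}.
\end{proof}

The algebras in Theorem~\ref{T:main} also have the property sought in \cite{CM}: all their realizations on Hilbert space give equivalent matrix norms. Indeed, let $\theta$ be a representation of an amenable operator algebra $\cA$, and let $\cA_1=\{a\oplus\theta(a):a\in\cA\}$. The proof of (i)$\Rightarrow$(vi) shows that $\cA^{**}$ and $\cA_1^{**}$ are completely isomorphic to von Neumann algebras. An algebra isomorphism between $C^*$-algebras is a $*$-isomorphism composed with a similarity \cite{Gar65}. Hence the map $\cA^{**}\to\cA_1^{**}$ is completely bounded, and so is $\theta$.

We close by noting that amenability cannot be removed from Theorem~\ref{T:main}.

\begin{eg}
Carne's algebra \cite{Car79} satisfies (iv) but not (i). In the other direction, embed $\ell^1$ isometrically in some $B(\cH)$ and place it in the upper right corner of $B(\cH\oplus\cH)$. The result is an operator algebra with zero product. It fails (ii), since $\ell^\infty$ has no finite cotype, and it clearly fails (vi) and the regularization property.
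\end{eg}

Two points are not settled here: whether the approximation property can be omitted from (ii), and whether the regularization property alone characterizes von Neumann algebras among dual Banach algebras.

\begin{thebibliography}{99}

\bibitem{AAP86} C.A. Akemann, J. Anderson and G.K. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. 38 (1986), 1239--1260.

\bibitem{BLM04} D.P. Blecher and C. Le Merdy, \emph{Operator algebras and their modules}, Oxford University Press, 2004.

\bibitem{BRS90} D.P. Blecher, Z.-J. Ruan and A.M. Sinclair, \emph{A characterization of operator algebras}, J. Funct. Anal. 89 (1990), 188--201.

\bibitem{BO08} N.P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{BP78} J.W. Bunce and W.L. Paschke, \emph{Quasi-expectations and amenable von Neumann algebras}, Proc. Amer. Math. Soc. 71 (1978), 232--236.

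\bibitem{Car79} T.K. Carne, \emph{Not all $H'$-algebras are operator algebras}, Math. Proc. Cambridge Philos. Soc. 86 (1979), 243--249.

\bibitem{CFO14} Y. Choi, I. Farah and N. Ozawa, \emph{A nonseparable amenable operator algebra which is not isomorphic to a $C^*$-algebra}, Forum Math. Sigma 2 (2014), e2.

\bibitem{CM} R. Clou\^atre and L.W. Marcoux, \emph{Residual finite dimensionality and representations of amenable operator algebras}, arXiv:1612.01050.

\bibitem{Con78} A. Connes, \emph{On the cohomology of operator algebras}, J. Funct. Anal. 28 (1978), 248--253.

\bibitem{CL89} P.C. Curtis and R.J. Loy, \emph{The structure of amenable Banach algebras}, J. London Math. Soc. 40 (1989), 89--104.

\bibitem{DGZ93} R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman, 1993.

\bibitem{DW79} R.S. Doran and J. Wichmann, \emph{Approximate identities and factorization in Banach modules}, Lecture Notes in Math. 768, Springer, 1979.

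\bibitem{EL77} E.G. Effros and E.C. Lance, \emph{Tensor products of operator algebras}, Adv. Math. 25 (1977), 1--34.

\bibitem{FLM77} T. Figiel, J. Lindenstrauss and V.D. Milman, \emph{The dimension of almost spherical sections of convex bodies}, Acta Math. 139 (1977), 53--94.

\bibitem{Gar65} L.T. Gardner, \emph{On isomorphisms of $C^*$-algebras}, Amer. J. Math. 87 (1965), 384--396.

\bibitem{Gif97} J.A. Gifford, \emph{Operator algebras with a reduction property}, PhD thesis, Australian National University, 1997, arXiv:1311.3822.

\bibitem{Haa83} U. Haagerup, \emph{All nuclear $C^*$-algebras are amenable}, Invent. Math. 74 (1983), 305--319.

\bibitem{Haa85} U. Haagerup, \emph{The Grothendieck inequality for bilinear forms on $C^*$-algebras}, Adv. Math. 56 (1985), 93--116.

\bibitem{Ham79} M. Hamana, \emph{Injective envelopes of operator systems}, Publ. Res. Inst. Math. Sci. 15 (1979), 773--785.

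\bibitem{Kal08} N.J. Kalton, \emph{The complemented subspace problem revisited}, Studia Math. 188 (2008), 223--257.

\bibitem{LT71} J. Lindenstrauss and L. Tzafriri, \emph{On the complemented subspaces problem}, Israel J. Math. 9 (1971), 263--269.

\bibitem{MP16} L.W. Marcoux and A.I. Popov, \emph{Abelian, amenable operator algebras are similar to $C^*$-algebras}, Duke Math. J. 165 (2016), 2391--2406.

\bibitem{Mat89} M. Mathieu, \emph{Rings of quotients of ultraprime Banach algebras, with applications to elementary operators}, Proc. Centre Math. Anal. Austral. Nat. Univ. 21 (1989), 297--317.

\bibitem{OAI} OpenAI, \emph{Kadison's similarity theorem through uniform derivation estimates}, preprint, 2026, github.com/openai/math.

\bibitem{Pis86} G. Pisier, \emph{Factorization of linear operators and geometry of Banach spaces}, CBMS Regional Conf. Ser. in Math. 60, Amer. Math. Soc., 1986.

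\bibitem{Run02} V. Runde, \emph{Lectures on amenability}, Lecture Notes in Math. 1774, Springer, 2002.

\bibitem{Run04} V. Runde, \emph{Dual Banach algebras: Connes-amenability, normal, virtual diagonals, and injectivity of the predual bimodule}, Math. Scand. 95 (2004), 124--144.

\bibitem{She77} M.V. \v Se\u\i nberg, \emph{A characterization of the algebra $C(\Omega)$ in terms of cohomology groups}, Uspehi Mat. Nauk 32 (1977), 203--204.

\bibitem{Sza81} A. Szankowski, \emph{$B(H)$ does not have the approximation property}, Acta Math. 147 (1981), 89--108.

\bibitem{TJ74} N. Tomczak-Jaegermann, \emph{The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$}, Studia Math. 50 (1974), 163--182.

\bibitem{Ton76} A.M. Tonge, \emph{Banach algebras and absolutely summing operators}, Math. Proc. Cambridge Philos. Soc. 80 (1976), 465--473.

\bibitem{Var75} N.Th. Varopoulos, \emph{A theorem on operator algebras}, Math. Scand. 37 (1975), 173--182.

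\end{thebibliography}

\end{document}
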